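\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,mathtools,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\cE{\mathcal{E}}
\newcommand\cN{\mathcal{N}}
\newcommand\cT{\mathcal{T}}
\newcommand\cX{\mathcal{X}}
\newcommand\sC{\mathscr{C}}
\newcommand\bC{\mathbb{C}}
\newcommand\bD{\mathbb{D}}
\newcommand\bR{\mathbb{R}}
\newcommand\bS{\mathbb{S}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\bi{\mathbf{i}}
\newcommand\Ob{\operatorname{Ob}}
\newcommand\Mor{\operatorname{Mor}}
\newcommand\Fuk{\operatorname{Fuk}}
\newcommand\id{\operatorname{id}}
\newcommand\lin{\mathrm{lin}}
\newcommand\Tb{{}^{\mathrm b}T}
\newcommand\dbar{\overline\partial}
\newcommand\tri{\null\hfill$\triangle$}
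\newcommand\step[1]{\medskip\noindent{\bf #1}}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}

\begin{abstract}
We construct the Fukaya category of closed exact Lagrangians in a stably polarized Liouville domain over the sphere spectrum.
It is a category enriched in finite spectra, built from the moduli spaces of holomorphic polygons of all arities and dimensions.
It is independent of choices up to equivalence, and its base change to $\bZ$ is the usual Fukaya $A_\infty$-category.
Earlier constructions from holomorphic curves work at the level of homotopy categories.

The construction passes through the $A_\infty$-flow categories of Bottman and Wehrheim.
We show that polygons form a \emph{framed} $A_\infty$-flow category, and that every framed $A_\infty$-flow category gives rise to a strictly associative spectral category.
The second step is a multiplicative version of the Cohen--Jones--Segal construction, which uses charts of the moduli spaces in place of embeddings into Euclidean spaces.
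\end{abstract}

\title{Fukaya categories over the sphere spectrum: from flow to spectral}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

An $A_\infty$-flow category, as defined by Bottman and Wehrheim \cite[\S3]{BW}, records the moduli spaces behind a Fukaya category before anything is counted.
It has a manifold $\cX(x_1\cdots x_k;y)$ for every string of inputs and every output, with boundary
\begin{equation}\label{eq:boundary}
\partial\cX(x_1\cdots x_k;y)
\;=\;
\bigcup_{i\le j,\ z}\cX(x_1\cdots x_{i-1}\,z\,x_{j+1}\cdots x_k;y)\times\cX(x_i\cdots x_j;z).
\end{equation}
Counting the points of the $0$-dimensional manifolds produces a linear $A_\infty$-category \cite[\S4.1]{BW}, and the main theorem of \cite{BW} is a 2-categorical version of this fact.
The manifolds of dimension at least $2$ play no part in either statement.

For $k=1$, Cohen, Jones, and Segal \cite{CJS} showed how to use all of the manifolds: if they are coherently framed, then they are the attaching data of a spectrum.
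The corresponding problem for all $k$ is to construct a Fukaya category enriched in spectra.
It has been solved at the level of homotopy categories in \cite{Large,PS1,PS2,ADP}.
That level does not suffice for forming modules, twisted complexes, or topological Hochschild homology.
There are two difficulties in going further:
\begin{itemize}
\item
The construction of \cite{CJS} embeds the manifolds into Euclidean orthants, whose corners are indexed by subsets of an ordered set.
The corners in \eqref{eq:boundary} are indexed by labelled trees, and the resulting products must satisfy infinitely many coherence conditions.

\smallskip

\item
The spaces of polygons need smooth structures and framings that respect \eqref{eq:boundary} for all $k$ at once.
\end{itemize}

\subsection{Framed $A_\infty$-flow categories and spectral categories}

This paper resolves both difficulties for closed exact Lagrangians.
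A \emph{stable polarization} of a Liouville domain $X$ is a stable isomorphism $TX\cong\Lambda\otimes\bC$ with $\Lambda$ a real vector bundle.
Cotangent bundles and smooth affine complete intersections have one.
A \emph{brane} is a closed exact Lagrangian together with a stable homotopy from its tangent planes to $\Lambda$.

\medskip
\noindent
{\bf Theorem \ref{thm:main}, paraphrased.}
{\it
The branes in a stably polarized Liouville domain $X$ are the objects of a spectral category $\Fuk(X;\bS)$, constructed from the moduli spaces of holomorphic polygons.
It is independent of choices up to equivalence.
The morphism spectrum of two transverse branes has one cell for each intersection point, and $\bZ\wedge\Fuk(X;\bS)$ is equivalent to the Fukaya $A_\infty$-category $\Fuk(X;\bZ)$.}
\medskip

The proof separates geometry from algebra in the manner of \cite{BW}.
The interface is the notion of a framed $A_\infty$-flow category in Definition~\ref{def:flow}.

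\medskip
\noindent
{\bf Theorem \ref{thm:polygons}, paraphrased.}
{\it The polygons with boundary on an ordered, generic collection of branes form a framed $A_\infty$-flow category.}

\medskip
\noindent
{\bf Theorem \ref{thm:realize}, paraphrased.}
{\it A framed $A_\infty$-flow category determines a spectral category, whose base change to $\bZ$ is the linear $A_\infty$-category obtained by counting.}
\medskip

For the first of these theorems we make the Cauchy--Riemann equation linear near the intersection points, so that gluing becomes an application of the ordinary implicit function theorem.
We then deform all linearized operators to a scalar model whose solutions are real polynomials.
In this model a coherent framing is given by an explicit formula (Lemma~\ref{lem:model}).

For the second we attach infinite collars to each moduli space and multiply by a half-line.
This turns the face inclusions in \eqref{eq:boundary} into open embeddings $Y(c')\times Y(c'')\to Y(c)$.
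A chart of $Y(c')$ and a chart of $Y(c'')$ then compose to a chart of $Y(c)$, and this composition is strictly associative.
The morphism spectra are homotopy colimits over categories of such charts.
Atiyah duality identifies their cellular chains with the bar--cobar resolution of the linear category.

\medskip
\begin{center}
\fbox{\parbox{0.85\columnwidth}{\centering
Our flow categories are smooth, graded, uncurved, and directed.
The ordering of the objects is removed by localization in \S\ref{ssec:fuk}.}}
\end{center}
\medskip

\subsection{Context in symplectic geometry}

\subsubsection{From Floer homotopy types to spectral Fukaya categories}

Large \cite{Large} constructed a spectral Donaldson--Fukaya category for stably framed Liouville manifolds.
Porcelli and Smith gave a construction by bordism of flow modules \cite{PS1} and extended it to general tangential structures \cite{PS2}.
Asplund, Deshmukh, and Pieloch \cite{ADP} constructed a wrapped version for stably polarized sectors, enriched in the homotopy category of modules over a ring spectrum.
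These are the closest earlier results.
Abouzaid and Blumberg \cite{AB} organize ordinary flow categories into a stable $\infty$-category (see also \cite{HO}), and announce multiplicative structures as the subject of later papers.
Another program is due to Lurie and Tanaka \cite{LT}.
To our knowledge, no construction from holomorphic curves with all higher coherences has appeared.

For Weinstein manifolds, microlocal sheaves with coefficients in spectra \cite{NS} give a spectral lift of the wrapped Fukaya category by the comparison theorem of \cite{GPS2}.
That lift is not defined in terms of moduli spaces.
Ours is, and it needs no Weinstein hypothesis.

\subsubsection{Sources of the method}

Outer collars indexed by metric trees go back to Boardman and Vogt \cite{BV}.
Our use of them with collapse maps follows the bar construction of Ching \cite{Ching}, and the work of Ching--Salvatore \cite{CS} and Malin \cite{Malin} on Koszul self-duality of operads of manifolds.
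Gluing by a linear model on the necks is adapted from Wehrheim's treatment of Morse trajectories \cite{We}; compare \cite{KM}.
Obtaining framings from a polarization by index theory is the approach of \cite{CJS,Large,PS2}.
Indexing stabilizations by all sub-operations is borrowed from Pardon \cite{Pa}.
Defining Fukaya categories by localizing directed categories is due to Abouzaid and Seidel; see \cite{GPS1}.

\subsubsection{Lagrangian correspondences, and the limits of this paper}

The morphism categories of the symplectic $(A_\infty,2)$-category proposed in \cite{BW} are the Fukaya categories of products $M_0^-\times M_1$.
Theorem~\ref{thm:main} lifts them to the sphere spectrum for closed exact polarized correspondences.
We do not construct the composition of correspondences at this level, and we do not treat wrapping or bubbling.
We also do not prove that our category agrees with those of \cite{Large,PS1,PS2,ADP} on passing to homotopy categories, or with the sheaf-theoretic one.

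\section{Preliminaries}

We begin with the combinatorics of \eqref{eq:boundary}.

\begin{definition}\label{def:quiver}
A \emph{directed quiver} consists of a finite or infinite sequence $\Ob=\{L_0<L_1<\cdots\}$ and, for $L>L'$, a finite set $\Mor(L,L')$ whose elements $x$ have degrees $|x|\in\bZ_{\ge0}$.
We use the following terminology.
\begin{itemize}
\item
$A_x\cong\bR^{|x|}$ is the space of real polynomials of degree less than $|x|$.

\item
A \emph{word} from $L^0$ to $L^k$ is a string $\tau=x_1\cdots x_k$ with $k\ge1$ and $x_i\in\Mor(L^{i-1},L^i)$.
We put $A_\tau\coloneqq\bigoplus A_{x_i}$ and $G_\tau\coloneqq\bR^{k-1}$, with one coordinate for each gap between letters.

\item
An \emph{operation} is a pair $c=(\tau;y)$ with $y\in\Mor(L^0,L^k)$ and
\[
d(c)\coloneqq|y|-\textstyle\sum|x_i|+k-1\;\ge\;1 .
\]

\item
If $c''=(\sigma;z)$ and $z$ is an input of $c'$, then substituting $\sigma$ for $z$ gives an operation $c$ with $d(c)=d(c')+d(c'')$.
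We call $b=(\sigma,z)$ a \emph{bracket} of $c$, with \emph{label} $z$.
It determines the outer factor $c'$ and the inner factor $c''$.

\item
A \emph{tree} for $c$ is a planar rooted tree $T$ with operations $c_v$ at its vertices which compose to $c$.
Its set $E(T)$ of internal edges consists of distinct brackets of $c$.
Each operation has finitely many trees.
\tri
\end{itemize}
\end{definition}

For a manifold with corners $M$, let $\Tb M$ be the bundle whose sections are the vector fields tangent to all faces.
Along a face with defining function $\rho$ it has the canonical nonzero section $\rho\partial_\rho$, and the quotient by this section is $\Tb$ of the face.

We work with orthogonal spectra.
We write $\bZ\wedge-$ for the smash product with the Eilenberg--MacLane spectrum, and identify its modules with chain complexes.
For a locally compact space $M$ with one-point compactification $M^+$, and a vector space $V$, let
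\[
\bD(M;V)\coloneqq\operatorname{Map}_*(M^+,\Sigma^\infty S^V).
\]
All our spaces $M^+$ have the homotopy type of finite complexes, so this spectrum needs no fibrant replacement.
It is covariant for open embeddings, by collapse.
It has associative products $\bD(M;V)\wedge\bD(M';V')\to\bD(M\times M';V\oplus V')$, and suspension equivalences $\bD(M;V)\to\bD(M\times V';V\oplus V')$.
If $U\subset M$ is open and $(M\setminus U)^+\subset M^+$ is a cofibration, there is a fiber sequence
\begin{equation}\label{eq:fiber}
\bD(U;V)\to\bD(M;V)\to\bD(M\setminus U;V).
\end{equation}

We will use two known results.
The first is Atiyah duality.

\begin{proposition}[\cite{At}]\label{prop:atiyah}
Let $M$ be the interior of a compact smooth $m$-manifold with boundary.
Let $(e_p\colon\bR^m\to M)_{p\in P}$ be a continuous family of smooth open embeddings such that $p\mapsto e_p(0)$ is a weak equivalence $P\to M$.
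Then $P_+\wedge\bD(\bR^m;V)\to\bD(M;V)$ is a stable equivalence.
\end{proposition}

\begin{proposition}[{\cite[\S5.1]{BMS}, \cite[\S3]{Ra}}]\label{prop:cellular}
Suppose that the morphism spectra of a spectral category have finite increasing filtrations, compatible with composition and units, whose $q$-th quotients $\mathrm{gr}_q$ are finite wedges of $q$-spheres.
Then its base change to $\bZ$ is equivalent to the dg category of cellular chains $\bigoplus_q\pi_q\mathrm{gr}_q$.
\end{proposition}

Indeed, filtering a bounded complex of finitely generated free groups by degree is a fully faithful monoidal functor to the filtered derived $\infty$-category.
Its image consists of the finitely filtered objects for which each $\mathrm{gr}_q$ is finitely generated, free, and concentrated in degree $q$.

\section{Framed $A_\infty$-flow categories}

The following is a smooth, directed, and framed version of the notion in \cite[\S3]{BW}.
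The maps to associahedra in that definition are not needed here.
Their only trace is the summand $G_\tau$.

\begin{definition}\label{def:flow}
A \emph{framed $A_\infty$-flow category} $\sC$ consists of a directed quiver and, for every operation $c=(\tau;y)$:
\begin{itemize}
\item
A compact smooth manifold with corners $\cX(c)$ of dimension $d(c)-1$, possibly empty, with interior $\cX^\circ(c)$.

\item
A vector bundle $\cT_c\to\cX(c)$ with a nowhere zero section $\nu_c$, and a surjection $\pi_c\colon\cT_c\to\Tb\cX(c)$ with kernel $\bR\nu_c$.

\item
For every bracket $b$, a diffeomorphism from $\cX(c')\times\cX(c'')$ onto a union $\partial_b$ of boundary hypersurfaces of $\cX(c)$, covered by an isomorphism $\cT_{c'}\oplus\cT_{c''}\cong\cT_c$.

\item
An isomorphism $\psi_c\colon\cT_c\oplus A_\tau\to A_y\oplus G_\tau$, called the \emph{framing}.
\end{itemize}
The bundle data need only be continuous.
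We require the following properties.
\begin{enumerate}
\item[\bf(i)]
The face maps and the isomorphisms covering them are associative.
Thus each tree gives a map $\cX(T)\coloneqq\prod_v\cX(c_v)\to\cX(c)$.

\item[\bf(ii)]
These maps give a bijection $\bigsqcup_T\prod_v\cX^\circ(c_v)\to\cX(c)$, and the piece indexed by $T$ consists of corner points of codimension $\#E(T)$.

\item[\bf(iii)]
On $\partial_b$ we have $\nu_c=\nu_{c'}+\nu_{c''}$ and $\pi_c(\nu_{c''})=-\rho_b\partial_{\rho_b}$, and $\pi_c=\pi_{c'}\oplus\pi_{c''}$ modulo $\rho_b\partial_{\rho_b}$.

\item[\bf(iv)]
On $\partial_b$ we have $\psi_c=(\psi_{c'}\oplus\id)\circ(\id\oplus\psi_{c''})$.
That is, the $A_z$-component of the output of $\psi_{c''}$ is fed into $\psi_{c'}$.
\tri
\end{enumerate}
\end{definition}

If $d(c)=1$, then $\cT_c=\bR\nu_c$, and the framing gives each point of $\cX(c)$ a sign.
The signed counts define operations $\mu_k$ on the free abelian groups generated by the sets $\Mor(L,L')$, in the sign convention of the bar construction.
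Adjoining units gives a directed $A_\infty$-category $\sC_\lin$ over $\bZ$.
The $A_\infty$-equations will also follow from the proof of Theorem~\ref{thm:realize}.

\begin{remark}[Multiplicative choices]\label{rmk:induction}
We will often attach data to each $\cX(c)$, subject to an associative rule that determines their restriction to $\partial_b$ from the data for $c'$ and $c''$.
We call such data \emph{multiplicative}.
By (i) and (ii), the data for operations with smaller $d$ fit together over $\partial\cX(c)$.
So a multiplicative system can be chosen by induction on $d(c)$, provided that the data always extend from $\partial\cX(c)$ to $\cX(c)$.
If the conditions on the data are convex and can be met locally, a partition of unity provides the extension, and we speak of a \emph{convex choice}.

The choice for $c$ involves only operations whose objects occur in $c$.
Hence choices made separately on disjoint subsets of $\Ob$ extend to all of $\Ob$.
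\tri
\end{remark}

\subsection{The flow category of holomorphic polygons}

Let $X$ be a Liouville domain of dimension $2n\ge2$.

\begin{definition}
A \emph{stable polarization} of $X$ is a Euclidean vector bundle $\Lambda$ with a symplectic isomorphism $E\coloneqq TX\oplus\bC^e\cong\Lambda\otimes\bC$.
After increasing $e$ we assume $\Lambda=\Lambda'\oplus\bR$.

A \emph{brane} is a closed connected exact Lagrangian $L$ in the interior of $X$, with a smooth path $(F_L^\theta)_{\theta\in[0,1]}$ of Lagrangian subbundles of $E|_L$ from $TL\oplus\bR^e$ to $\Lambda|_L$.
A \emph{shift} of a brane is obtained by appending a loop that turns the last summand $\bR\subset\bC$ through a multiple of $\pi$.
Isotopies of branes are through branes.
\tri
\end{definition}

At a transverse point $z\in L\cap L'$, the two paths join the stabilized tangent planes.
This determines the degree $|z|$ and the orientation line of $z$.
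It thereby determines a Fukaya $A_\infty$-category $\Fuk(X;\bZ)$ whose objects are the branes; see \cite[\S\S11--12]{Se}, and \cite[\S5.3]{GPS2} for nontrivial $\Lambda$.

\begin{theorem}\label{thm:polygons}
Let $\Ob=\{L_0<L_1<\cdots\}$ be a sequence of branes which are pairwise transverse and have no triple intersections.
For $L>L'$ put $\Mor(L,L')\coloneqq L\cap L'$, and suppose that all these points have nonnegative degree.
Then the spaces of broken holomorphic polygons form a framed $A_\infty$-flow category $\sC$, and $\sC_\lin$ is the directed subcategory of $\Fuk(X;\bZ)$ on $\Ob$.
Choices made on disjoint subsets of $\Ob$ extend to $\Ob$.
\end{theorem}

The condition on degrees can always be achieved by shifting $L_1,L_2,\ldots$ in turn.

The domain of a polygon with $k$ inputs is the closed upper half-plane, punctured at $0=w_1<\cdots<w_k$ and with output at $\infty$, up to dilation.
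Around $w_i$ we use the strip coordinates $w-w_i=-e^{-\pi(s+\bi t)}$, and the output end is centered at $w_1$.
Domains are glued by inserting a small copy of the inner configuration, with its first puncture placed at the relevant puncture of the outer one.
Thus every end and every neck is a round half-annulus centered at a puncture.

For each pair $L>L'$ choose disjoint Darboux balls around the points of $L\cap L'$, in which $L=\bR^n$ and $L'=\bi\bR^n$.
Choose consistent domain-dependent almost complex structures $J$ as in \cite[(9i)]{Se}, without Hamiltonian terms and of contact type near $\partial X$.
We require the translation-invariant structure used on the strips, ends, and necks of type $(L,L')$ to be standard on these balls.

We use the following standard facts \cite[\S\S8, 9, 11]{Se}, \cite{FHS}.
For generic choices all polygons are regular, and the space $\cX^\circ(c)$ of unbroken polygons has dimension $d(c)-1$.
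The space $\cX(c)$ of broken polygons is compact and Hausdorff.
Our restrictions do not affect regularity, since a nonconstant strip leaves the balls and there are no constant polygons with $k\ge2$.

\begin{lemma}\label{lem:charts}
The spaces $\cX(c)$ have smooth structures and data $(\cT_c,\nu_c,\pi_c)$ satisfying (i)--(iii) of Definition~\ref{def:flow}.
\end{lemma}

\begin{proof}
Fix a broken polygon $(u_v)$ with tree $T$.
Remove the freedom to dilate each component as follows.
If it has $k\ge2$ inputs, require $w_k=1$.
If it is a strip, require a fixed point of the domain to map to a hypersurface transverse to $\partial_su_v$.
Cut each end of each component along a half-circle beyond which $u_v$ stays in the Darboux ball and $J$ is standard.
Call the remaining compact surfaces $S_v$ the \emph{pieces}.

Near a cut, a solution has the form
\[
u(s,t)=\textstyle\sum_{m\in\bZ+1/2}a_me^{\pi m(s+\bi t)},\qquad a_m\in\bR^n .
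\]
Split its boundary value as $u^-+u^+$, into the modes that decay and the modes that grow towards the removed end.
We work with maps of class $W^{1,3}$.
Near a cut, Schwarz reflection turns $S_v$ into a cylinder, so its corners play no role and the splitting is bounded.

The solutions on $S_v$ near $u_v$ with $u^+=0$ at all cuts are the restrictions of solutions on the punctured domain.
The linearization of $(\dbar_Ju,u^+)$ at $u_v$, including variations of the punctures, is onto.
To see this, reduce to $u^+=0$, extend the inhomogeneous term by zero, and use regularity on the punctured domain.
By the implicit function theorem, the normalized solutions on $S_v$ near $u_v$ are smoothly parametrized by a point $\xi_v\in\cX^\circ(c_v)$ and the values $u^+$ at the cuts.

Two pieces $u,\tilde u$ are joined by a solution on a neck of length $R$ exactly when
\begin{equation}\label{eq:match}
u^+=Q(\rho)\tilde u^-,\qquad \tilde u^+=Q(\rho)u^-,\qquad \rho\coloneqq e^{-\pi R/2}.
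\end{equation}
Here $Q(\rho)$ multiplies the $m$-th mode by $\rho^{2|m|}$.
It is analytic in $\rho\in(-1,1)$, and $Q(0)=0$.
Impose \eqref{eq:match} with a parameter $\rho_b$ at each $b\in E(T)$, and impose $u^+=0$ at the other cuts.
The gluing parameters of the domain are monomials in the $\rho_b$, so $J$ depends smoothly on $\rho$ on the pieces.
By the implicit function theorem these equations have a unique small solution, smooth in $(\xi_v,\rho_b)$.

For $\rho_b\ge0$ this solution is a broken polygon, whose necks stay in the balls by the maximum principle.
Conversely, a broken polygon close to $(u_v)$ has uniquely determined normalized pieces, and its necks lie in the balls.
It therefore solves the same equations.
Thus $(\xi_v,\rho_b)$ is a chart of $\cX(c)$.

By elliptic regularity, the maps on the pieces and on any bounded part of the necks depend smoothly on $(\xi,\rho)$.
In a second chart the cuts are displaced by smooth functions of these maps.
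So each remaining $\rho_b$ changes by a smooth positive factor, and the new $\xi_v$ are smooth functions of $(\xi,\rho)$.
On $\rho_b=0$ the equations decouple, and the chart restricts to a product of charts for $c'$ and $c''$.
This gives the smooth structures and the face maps.

Before dividing by dilations, the unbroken solutions form a principal $\bR$-bundle over $\cX^\circ(c)$.
Let $\cT_c$ be the quotient of its tangent bundle by $\bR$.
In a chart, the piece $S_v$ sits in the half-plane with some dilation factor $e^{-2h_v}$, and $(\xi_v,h_v)$ are coordinates on this principal bundle.
If the edge $b$ leads from $v$ to the next vertex $v^+$ towards the root, then
\[
\log\rho_b=h_{v^+}-h_v+\text{const}.
\]
Extend $\cT_c$ over the boundary by the frame $(\partial_{\xi_v},\partial_{h_v})$.
A change of chart adds smooth functions of $(\xi,\rho)$ to the $h_v$, so this is well defined.
On $\rho_b=0$, the new coordinates on either side of $b$ depend only on the old ones on that side, so $\cT_c=\cT_{c'}\oplus\cT_{c''}$.
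Put $\nu_c\coloneqq\sum_v\partial_{h_v}$, and let $\pi_c$ be the derivative of $(\xi,h)\mapsto(\xi,\rho)$.
Then (iii) follows from the displayed formula.
\end{proof}

\subsection{Framings}

We will deform the linearized operators on $u^*E$ along the boundary conditions $F^\theta$.
Let $J^\theta$ be the path from $J\oplus\bi$ to the complex structure of $\Lambda\otimes\bC$ given by the standard contraction of the space of compatible complex structures.
Over the ball at $z\in\Mor(L,L')$, trivialize $(E,J^\theta)$ unitarily so that $F_L^\theta$ and $F_{L'}^\theta$ become constant.
We take the Darboux trivialization for $\theta=0$, and one that respects $\Lambda'\oplus\bR$ for $\theta=1$.
Radial transport for a path of unitary connections preserving these subbundles does this.

Consider operators $\mathsf A_z^\theta=J^\theta\partial_t+\Sigma^\theta(t)$, with $\Sigma^\theta$ symmetric, on paths from $F_L^\theta$ to $F_{L'}^\theta$.
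We prescribe
\[
\Sigma^0=0\oplus\tfrac\pi2\ \text{ on }T_zX\oplus\bC^e,
\qquad
\Sigma^1=\tfrac\pi2\oplus\bigl(\tfrac\pi2-\pi|z|\bigr)\ \text{ on }(\Lambda'_z\otimes\bC)\oplus\bC .
\]
Both operators are invertible.
Invertible operators of this form, together with a path between the two boundary conditions, are classified up to homotopy by their Maslov index.
This is the index of the corresponding operator on a half-plane with no inputs \cite[\S11]{Se}.
It equals $|z|$ for $\theta=0$ by definition, and for $\theta=1$ by \eqref{eq:polys} below.
So we may fix, for each $z$, a path of invertible operators $\mathsf A_z^\theta$.

Call a family of linear Cauchy--Riemann operators over $\cX(c)\times[0,1]$ \emph{admissible} if every point has a chart as in Lemma~\ref{lem:charts}, with cuts sufficiently far out, in which
\begin{itemize}
\item the operators equal $\partial_s+\mathsf A_z^\theta$ on the ends and necks, and
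\item their coefficients vary continuously in $C^\infty$ on the pieces.
\end{itemize}
We also allow the addition of finite rank terms which are supported on the pieces and vary continuously there.
Admissibility is a convex condition.
It can be met locally with given boundary values, by extending the coefficients on the pieces.

\begin{lemma}\label{lem:linear}
In an admissible family, surjectivity is an open condition.
Where it holds, the kernels form a vector bundle, whose fiber over a broken polygon is the kernel on the broken domain.
\end{lemma}

\begin{proof}
Replace each end and neck by the boundary conditions used in Lemma~\ref{lem:charts}.
Now $u^\pm$ are defined by the spectral projections of $\mathsf A_z^\theta$, and $Q=\exp(-R|\mathsf A_z^\theta|)$.
This changes neither kernel nor cokernel.
The resulting Fredholm operators on the pieces are norm continuous in all parameters, including $R=\infty$.
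\end{proof}

We next describe the scalar model.
On each domain choose a positive function $\gamma$, up to a constant factor on each component.
On an end or neck with label $z$ and center $w_i$, we require it to be a multiple of $|w-w_i|^{|z|-1/2}$.
The form $d\log\gamma$ is a convex choice, so we take it to be multiplicative.
Put
\[
D_\gamma f\coloneqq\gamma^{-1}\dbar(\gamma f),
\]
for $f$ real on the boundary and of class $W^{1,2}$ in strip coordinates.
On the ends and necks this is $\partial_s+\bi\partial_t+\frac\pi2-\pi|z|$.
If $\gamma f$ is holomorphic near a puncture, then $f$ is square integrable there exactly when
\begin{equation}\label{eq:polys}
\gamma f=O\bigl((w-w_i)^{|x_i|}\bigr)\ \text{ at an input},
\qquad
\gamma f=O\bigl(w^{|y|-1}\bigr)\ \text{ at the output}.
\end{equation}
Thus $D_\gamma$ has index $|y|-\sum|x_i|$, and on a half-plane with no inputs it is onto with kernel $A_y$.
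Let $\gamma_0$ be chosen in the same way with all degrees replaced by $0$.
Then $D_{\gamma_0}$ is invertible.

Let $B(c)$ be the set of brackets of $c$ together with the letters of $\tau$.
For $b\in B(c)$ with label $z$ put $A_b\coloneqq A_z$; a letter is its own label.
On the face $\partial_b$, the sets $B(c')$ and $B(c'')$ are disjoint subsets of $B(c)$, with the letter $z$ of $c'$ corresponding to $b$.
Choose the following multiplicatively.
\begin{itemize}
\item
Continuous functions $\chi_b\colon\cX(c)\to[0,1]$, with $\chi_b=1$ if $b$ is a letter.
On a face, $\chi_b$ is inherited from $c'$ or $c''$, and is zero if $b$ belongs to neither.
In particular $\chi_b=1$ on $\partial_b$.

\item
A half-circle $C_y$ of radius $r'_y$ on the output end, surrounding all punctures.

\item
Over the support of $\chi_b$, a cutoff $\beta_b=\beta(|w-w_b|/r_b)$ on one component, centered at a puncture $w_b$.
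Here $\beta=1$ on $[0,1]$ and $\beta=0$ on $[2,\infty)$.
If $b$ is a letter, $w_b$ is its puncture.
If $b$ is a bracket, we also choose a concentric half-circle $C_b$ of radius $r_b'<r_b$.
On $\partial_b$, the cutoff is that of the letter $z$ of $c'$, and $C_b$ is the output half-circle of $c''$.
\end{itemize}
Let $\Omega_b$ be the closed region from radius $2r_b$ inward to $C_b$, or to the puncture if $b$ is a letter.
We require the $\Omega_b$ and the exterior of $C_y$ to be pairwise disjoint, and $\Omega_b$ to contain no node or puncture other than $b$.
These are open conditions.
So radii given over a compact part of $\partial\cX(c)$ extend to a neighborhood, and $\chi_b$ extends with support in that neighborhood.
For the letters and the output, we extend over all of $\cX(c)$ by taking the radii small and large, respectively.

For $a\in A_b$ put
\[
\kappa_b(a)\coloneqq-\chi_b\,\frac{|\gamma(w_b+\bi r_b)|}{\gamma}\;a\Bigl(\frac{w-w_b}{r_b}\Bigr)\,\dbar\beta_b .
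\]
Expand $\gamma f/|\gamma(w_b+\bi r'_b)|$ on $C_b$ in powers of $(w-w_b)/r_b'$, using Schwarz reflection.
Let $\lambda_b(f)\in A_b$ be the part of degrees $0,\ldots,|z|-1$.
Define $\lambda_y(f)\in A_y$ in the same way on $C_y$.

\begin{lemma}\label{lem:model}
The operator $(f,(a_b))\mapsto D_\gamma f+\sum_{b\in B(c)}\kappa_b(a_b)$ is onto.
If $K$ is its kernel, then the map $K\oplus A_\tau\to\bigoplus_{b\in B(c)}A_b\oplus A_y$ that sends $(f,(a_b),(a_x'))$ to
\begin{equation}\label{eq:model}
a_b+\chi_b\lambda_b(f)\ \text{ for brackets }b,
\qquad
a_x+a_x'\ \text{ for letters }x,
\qquad
\lambda_y(f)
\end{equation}
is an isomorphism.
On a face, it is the composite of the isomorphisms for $c''$ and $c'$ as in Definition~\ref{def:flow}(iv), plus the identity on the remaining $A_b$.
\end{lemma}

\begin{proof}
The operator and the map \eqref{eq:model} together form a Fredholm operator of index $0$.
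So it suffices to show that they have no common kernel.
Suppose that both vanish on $(f,(a_b),(a'_x))$.
If $\chi_b=0$, then $a_b=0$.

On the component containing the output, the function
\[
P\coloneqq\gamma f-\textstyle\sum_b\chi_b\,|\gamma(w_b+\bi r_b)|\,\beta_b\;a_b\bigl((w-w_b)/r_b\bigr)
\]
is holomorphic and real on the boundary.
By \eqref{eq:polys} it is a polynomial of degree less than $|y|$.
It equals $\gamma f$ on $C_y$, so $\lambda_y(f)=0$ gives $P=0$.

The regions $\Omega_b$ on this component are nested or lie side by side, and we treat them from the outside in.
Suppose that $a_{b'}=0$ for all $b'$ surrounding $b$.
If $b$ is neither a node nor a letter, then only the $b$-th summand contributes to $\gamma f$ on $C_b$.
So $\lambda_b(f)=\chi_b\Delta a_b$ for a positive diagonal matrix $\Delta$, and $(1+\chi_b^2\Delta)a_b=0$ gives $a_b=0$.
If $b$ is a node or a letter with label $z$, then near it $\gamma f$ is a nonzero multiple of $a_b((w-w_b)/r_b)$.
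This vanishes to order $|z|$ by \eqref{eq:polys}, so again $a_b=0$.

Hence $f=0$ on this component.
Moreover, \eqref{eq:model} gives $a'_x=0$ at its letters and $\lambda_b(f)=0$ at its nodes.
The argument now repeats on the next components.
The last claim is read off from \eqref{eq:model}, since $\chi_b=1$ on $\partial_b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:polygons}]
By Lemma~\ref{lem:charts}, it remains to construct the framings and to compare signs.

\step{Step 1: $\cT_c$ as a kernel.}
Regard $\delta\in G_\tau$ as a variation of the numbers $\log(w_{i+1}-w_i)$, and let $\delta w_i$ be the induced variation of $w_i$.
Choose, linearly in $\delta$, a vector field $\zeta$ on the domain which is tangent to the boundary and equals $\delta w_i\,\partial_w$ on each end or neck centered at $w_i$.
On a piece $S_v$ whose output is centered at $w_i$, we ask that $\zeta_v\coloneqq\zeta-\delta w_i\,\partial_w$, written in the coordinate of $S_v$, vary continuously.
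The prescribed values of $\zeta_v$ are sums of terms $e^{2h_v}(w_{j+1}-w_j)\delta_j$.
These are continuous up to the boundary, where only the gaps of the component containing $S_v$ survive.
So $\zeta$ is a convex choice, and we take it to be multiplicative.

Differentiating the Cauchy--Riemann equation along a path of solutions gives
\[
D_uf+\Upsilon(\delta)=0,\qquad f\coloneqq\dot u+du(\zeta).
\]
Here $\Upsilon(\delta)$ comes from the variation of $J$ and of the complex structure of the domain.
It vanishes on ends and necks, where the flow of $\zeta$ preserves the strip coordinates.
On $S_v$ we have $f=\dot u_v+du_v(\zeta_v+2\dot h_v\,w\partial_w)$, which is continuous up to the boundary of the chart.
Thus $(f,\delta)$ defines a multiplicative bundle map $\cT_c\to\ker(D_u+\Upsilon)$.
It is an isomorphism over unbroken polygons by regularity, and hence everywhere.

\step{Step 2: The deformation.}
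Put $D^0\coloneqq D_u\oplus D_{\gamma_0}^{\oplus e}$.
Let $D^1$ be $D_\gamma$ on the last summand of $\Lambda\otimes\bC$.
On $\Lambda'\otimes\bC$, let it be $D_{\gamma_0}$ tensored with a flat metric connection on $u^*\Lambda'$ that is trivial on ends and necks.
This part is invertible.

Such connections can be chosen multiplicatively.
They amount to trivializations of $u^*\Lambda'$ over the domain, with nodes and punctures filled in, that are the identity at the output.
Parallel transport along vertical rays, for any metric connection on $\Lambda'$, gives a continuous multiplicative trivialization.
We choose inductively a multiplicative homotopy from it to a trivialization that is smooth on each domain and constant on ends and necks.
Homotopy extension provides a continuous extension over $\cX(c)$, and a small perturbation achieves these two conditions.

Now make a convex choice of an admissible multiplicative path $D^\theta$ from $D^0$ to $D^1$, with complex structures $J^\theta$ and boundary conditions $F^\theta$.

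\step{Step 3: Stabilization.}
We will choose finite-dimensional spaces $U_c$ and put
\[
W_c\coloneqq\textstyle\bigoplus_{b\in B(c)}A_b\;\oplus\;\bigoplus_{\tilde c}U_{\tilde c},
\]
where $\tilde c$ runs over the operations that occur at a vertex of some tree for $c$.
On a face with label $z$, no $\tilde c$ occurs for both $c'$ and $c''$.
Indeed, it would be unary, with input of degree at least $|z|$ and output of degree at most $|z|$.
So $W_c=W_{c'}\oplus W_{c''}\oplus W^\perp$.
Consider the operators
\begin{equation}\label{eq:total}
(f,\delta,(a_b),(q_{\tilde c}))\;\longmapsto\;
D^\theta f+(1-\theta)\Upsilon(\delta)+\theta\textstyle\sum_b\kappa_b(a_b)+\sum_{\tilde c}\kappa_{\tilde c}(q_{\tilde c}),
\end{equation}
with antilinear parts taken with respect to $J^\theta$.
The finite rank terms $\kappa_{\tilde c}$ are to be multiplicative, to vanish on $W^\perp$ over each face, and to vanish for $\theta=0,1$.
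For $\tilde c\ne c$ they are convex choices.

By induction, regularity, and Lemma~\ref{lem:model}, the operator \eqref{eq:total} is then onto along the boundary of $\cX(c)\times[0,1]$.
By Lemma~\ref{lem:linear}, it can fail to be onto only on a compact subset of the interior.
We choose $U_c$ and $\kappa_c$, supported in the interior, to cover the cokernels there.
The kernels now form a bundle $K_c$ over $\cX(c)\times[0,1]$.
On faces $K_c=K_{c'}\oplus K_{c''}\oplus W^\perp$, and at $\theta=0$ we have $K_c=\cT_c\oplus W_c$.

\step{Step 4: The framing.}
We construct isomorphisms
\[
\Phi_c\colon K_c\oplus A_\tau\to W_c\oplus A_y\oplus G_\tau
\]
which on faces are the composite of $\Phi_{c''}$ and $\Phi_{c'}$, plus the identity of $W^\perp$.
At $\theta=1$, $\Phi_c$ is to be \eqref{eq:model} plus the identity of $G_\tau$ and of the $U_{\tilde c}$.
At $\theta=0$, it is to have the form $\id_{W_c}\oplus\psi_c$.

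By induction $\Phi_c$ is given on $\partial\cX(c)\times[0,1]\cup\cX(c)\times\{1\}$.
This is a deformation retract, so $\Phi_c$ extends.
At $\theta=0$ it already has the required form over $\partial\cX(c)$.
The bundle $\cT_c\oplus A_\tau$ has rank $m>\dim\cX(c)$, and the pair $(GL_{m+\dim W_c}(\bR),GL_m(\bR))$ is $(m-1)$-connected.
So $\Phi_c|_{\theta=0}$ is homotopic, relative to $\partial\cX(c)$, to an isomorphism of the required form.
We absorb this homotopy into $\Phi_c$ by homotopy extension.
The resulting $\psi_c$ satisfy (iv).

\step{Step 5: Signs.}
The signs of $\Fuk(X;\bZ)$ are defined by gluing half-planes to the inputs and deforming the result to the half-plane of the output.
The paths $D^\theta$ and $\mathsf A^\theta_z$ carry this recipe to the scalar model, and identify the orientation line of $z$ with that of $A_z$.
Lemma~\ref{lem:model} holds, with the same proof, when components without inputs are allowed.
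Its isomorphism is multiplicative and continuous under gluing.
On a half-plane without inputs it is $\lambda_y$, which preserves the orientation of $A_y$.
So it induces the same isomorphism of determinant lines as the recipe does.
Finally, $G_\tau$ modulo dilation is the tangent space of the associahedron, and supplies its orientation.
Hence $\sC_\lin$ is the directed Fukaya category, written in the sign convention of the bar construction.

All choices were made for single generators, for pairs or sequences of objects, or as in Remark~\ref{rmk:induction}.
This proves the last assertion of the theorem.
\end{proof}

Isotopies fit into the same framework.
Suppose that $L>L'$ are as in Theorem~\ref{thm:polygons}, and that $L$ is isotopic to a shift of $L'$.
Counting half-planes with moving boundary condition gives the \emph{continuation cocycle}, of some degree $m$.
It is an isomorphism in the cohomology category of $\Fuk(X;\bZ)$; see \cite[(8k)]{Se}.
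Since it is nonzero, $m\ge0$.

\begin{lemma}\label{lem:isotopy}
The flow category on $\{L,L'\}$ extends to a framed $A_\infty$-flow category with objects $L>\bullet>L'$ and the following properties.
The set $\Mor(L,\bullet)$ has a single element $x_1$, of degree $0$.
The set $\Mor(\bullet,L')$ has a single element $x_2$, of degree $m$.
The product $\mu_2(x_1,x_2)$ is the continuation cocycle up to sign.
\end{lemma}

\begin{proof}
Let $\cX(x_1x_2;y)$ consist of broken half-planes with output $y$, up to dilation, whose boundary condition runs through the isotopy along $[w_1,w_2]$.
There are no punctures at $w_1,w_2$.
We take the isotopy and $J$ generic.
Only strips at the output can break off, and Lemma~\ref{lem:charts} applies unchanged.
In Step 1 above we take $\zeta$ to be the dilation field along $[w_1,w_2]$.

The isotopy of branes extends $F_L^\theta$ and $F_{L'}^\theta$ over $[w_1,w_2]$.
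At $\theta=1$ we obtain the boundary condition $\Lambda'\oplus e^{\bi\pi\phi}\bR$, where $\phi$ runs from $m$ to $0$; the number of half-turns is fixed by the index $|y|-m$.
On the innermost component we now take $\gamma=(w-w_2)^m\gamma_1$.
Here $\gamma_1$ is nowhere zero and has argument $-\pi\phi$ on the boundary, and $\gamma$ is positive and of the previous form on ends and necks.
This is again a convex choice, of $d\log\gamma_1$.
Then $\gamma f$ is real on the boundary and satisfies \eqref{eq:polys}.
So Lemma~\ref{lem:model} and Steps 2--5 apply as before.
\end{proof}

\section{Extracting spectral categories from framed $A_\infty$-flow categories}

\subsection{From flow categories to directed spectral categories}

We first replace the face inclusions of a framed $A_\infty$-flow category by open embeddings.

\begin{lemma}\label{lem:open}
There are smooth manifolds $Y(c)$ of dimension $d(c)$, associative open embeddings $Y(c')\times Y(c'')\to Y(c)$, and isomorphisms
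\[
\Psi_c\colon TY(c)\oplus A_\tau\to A_y\oplus G_\tau
\]
which restrict on $Y(c')\times Y(c'')$ to the composite of $\Psi_{c''}$ and $\Psi_{c'}$.
\end{lemma}

\begin{proof}
We start with coherent collars, as in \cite{Qin}.
Near each $\partial_b$ we want an inward vector field $V_b$, tangent to the other faces.
These fields are to commute near the corners, and to restrict on each other face to the fields chosen for its factors.
We choose them one at a time.
The conditions on the next field $V_b$ are convex, and they can be met near any point of $\partial_b$.
If the point lies on faces already treated, then $V_b$ is prescribed on their intersection, and we spread it by their flows.
Otherwise we extend its prescribed values from the other faces.
We patch by a partition of unity which is invariant under the earlier flows near their faces.

Let $\rho_b\in[0,\varepsilon(c)]$ be the time coordinate of $V_b$.
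We take $\varepsilon(c)$ so small that on every face these collars are restrictions of the collars of the factors.
Put
\[
Y(c)\coloneqq\Bigl(\bigsqcup_T\cX(T)\times[-1,\infty)^{E(T)}\Big/\sim\Bigr)\times(0,\infty),
\]
where an edge of length $\ell_b=-1$ is contracted by the face map.
We regard the last coordinate as the length of the root edge.
The collars make $Y(c)$ a smooth manifold, with $\ell_b=-1-\rho_b$ inside $\cX(c)$.
It is the interior of a compact manifold with boundary.
Grafting trees turns the root edge of $c''$ into the edge $b$.
This identifies $Y(c')\times Y(c'')$ with the open set $\{\ell_b>0\}$, and it is associative.

It remains to identify $TY(c)$ multiplicatively with the pullback of $\cT_c$.
Let $j_c\colon\Tb\cX(c)\to T\cX(c)$ be the isomorphism which is the identity outside the collars and along their level sets, and which sends $\rho_b\partial_{\rho_b}$ to $g(\rho_b)\partial_{\rho_b}$.
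Here $g>0$, $g(0)=1$, and $g(\rho)=\rho$ near $\varepsilon(c)$.
Make a convex choice of functionals $\alpha_c$ on $\cT_c$ with $\alpha_c(\nu_c)=1$ and with $\alpha_c=\alpha_{c'}\oplus0$ on faces.
Then
\[
\iota_c\coloneqq(j_c\pi_c,\alpha_c)\colon\cT_c\to T\cX(c)\oplus\bR
\]
is an isomorphism.

Over the part of $Y(c)$ indexed by $T$, the tangent bundle is $T\cX(T)\oplus\bR^{V(T)}$, where the coordinate of a vertex is the length of its outgoing edge.
For $H\subset E(T)$, contract the edges outside $H$.
Let $\iota^H\colon\cT_c\to TY(c)$ be the direct sum of the maps $\iota$ at the resulting vertices.
With $\omega_b\coloneqq\min(\ell_b+1,1)$, put
\[
\hat\iota\coloneqq\sum_{H\subset E(T)}\ \prod_{b\in H}\omega_b\prod_{b\notin H}(1-\omega_b)\;\iota^H .
\]
This is continuous across $\ell_b=-1$.
On $\{\ell_b>0\}$ it is the direct sum of the maps for $c'$ and $c''$.

We claim that $\hat\iota$ is invertible.
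By Definition~\ref{def:flow}(iii), $\iota^H$ sends $\sum a_v\nu_{c_v}$ into $\bR^{V(T)}$.
The coordinate at $v$ is $a_v$ if $v$ is the root or its outgoing edge is in $H$, and is $a_v-a_{v^+}$ otherwise.
These matrices are all unipotent and triangular for one ordering of the vertices.
On the quotients, $\iota^H$ induces a map $\Tb\cX(T)\to T\cX(T)$ of the same form as $j$, with some positive functions $g$ on the collars of $\cX(T)$.
Both properties are preserved by convex combinations, which proves the claim.
Set $\Psi_c\coloneqq\psi_c\circ(\hat\iota^{-1}\oplus\id)$.
\end{proof}

\begin{theorem}\label{thm:realize}
Let $\sC$ be a framed $A_\infty$-flow category.
Then there is a spectral category $\sC_\bS$ with the same objects, with $\sC_\bS(L,L)=\bS$ and $\sC_\bS(L,L')=*$ for $L<L'$, such that:
\begin{enumerate}
\item[\bf(i)]
$\bZ\wedge\sC_\bS$ is equivalent to $\sC_\lin$.

\item[\bf(ii)]
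For $L>L'$, the spectrum $\sC_\bS(L,L')$ is equivalent to a finite spectrum with one cell of dimension $-|x|$ for each $x\in\Mor(L,L')$.

\item[\bf(iii)]
Suppose that $|x|<|y|$ and that no element of $\Mor(L,L')$ has degree strictly between them.
Then the cell of $x$ is attached to the cell of $y$ by the framed bordism class of the closed manifold $\cX(x;y)$, up to sign.

\item[\bf(iv)]
Let $\sC'$ be the restriction of $\sC$, with the choices of Lemma~\ref{lem:open}, to a subset of the objects.
Then there is a functor $\sC'_\bS\to\sC_\bS$, compatible with (i), which is an equivalence on morphism spectra.
\end{enumerate}
\end{theorem}

\begin{proof}
\step{Step 1: The category of charts.}
For an operation $c=(\sigma;z)$, let $\cE(c)$ be the space of smooth open embeddings
\[
e\colon A_z\times G_\sigma\to Y(c)\times A_\sigma
\qquad\text{with}\qquad
e(0)\in Y(c)\times\{0\},\quad de(0)=\Psi_c^{-1}.
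\]
The map from open embeddings to frames is a Serre fibration with contractible fibers.
So $e\mapsto e(0)$ is a weak equivalence $\cE(c)\to Y(c)$.
Let $Y(z;z)$ and $\cE(z;z)$ be points.
For all other pairs that are not operations, let both be empty.

Given words $\tau$ and $\tau'=z_1\cdots z_m$, there is at most one decomposition $\tau=\sigma_1\cdots\sigma_m$ in which $\sigma_j$ has the same endpoints as $z_j$.
Put
\[
Y(\tau,\tau')\coloneqq\textstyle\prod_jY(\sigma_j;z_j),\qquad
\cE(\tau,\tau')\coloneqq\prod_j\cE(\sigma_j;z_j),\qquad
G_{\tau/\tau'}\coloneqq\bigoplus_jG_{\sigma_j}.
\]
The first two are empty if there is no such decomposition.
A point of $\cE(\tau,\tau')$ is an open embedding $A_{\tau'}\times G_{\tau/\tau'}\to Y(\tau,\tau')\times A_\tau$.
We compose two such points by composing the embeddings and then grafting.
By Lemma~\ref{lem:open} this preserves the condition on the derivative, and it is associative.
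So the words from $L$ to $L'$ are the objects of a topological category $\cE_{LL'}$.
Concatenation gives associative functors $\cE_{LL'}\times\cE_{L'L''}\to\cE_{LL''}$.

\step{Step 2: Spaces of forests.}
As a set, let
\[
Z(\tau)\coloneqq\bigsqcup_{\tau'=z_1\cdots z_m}Y(\tau,\tau')\times[0,\infty)^{m-1}\times(0,\infty).
\]
A point is a row of $m$ metric trees, some of them trivial, with a number $s_j$ after the $j$-th tree.
To topologize $Z(\tau)$, we allow root edges of length $0$ and identify the new points with old ones by the following rule.
In a tree with root length $0$, keep the maximal subtrees whose outgoing edges have positive length.
Turn the other leaves into trivial trees, discard the rest, and put $s=0$ in the new gaps.

When the length of a kept edge tends to $0$, the same rule applies again, so these attaching maps are continuous.
They are proper, because the discarded part has all $\ell_b\le0$ and so ranges over a compact set.
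Hence $Z(\tau)$ is locally compact, and $Z(\tau)^+$ is built by attaching finitely many finite CW pairs.
Its strata are
\[
Z(\tau;\tau',I)\coloneqq Y(\tau,\tau')\times(0,\infty)^I,\qquad I\coloneqq\{j\mid s_j>0\}\ni m .
\]

The functions $\max(\ell_b,0)$, including the root lengths, and the numbers $s$ at the gaps of $\tau$ are continuous on $Z(\tau)$ when extended by $0$.
Grafting and juxtaposition define maps
\begin{equation}\label{eq:actions}
Z(\tau')\times Y(\tau,\tau')\to Z(\tau),
\qquad
Z(\tau_1)\times Z(\tau_2)\to Z(\tau_1\tau_2).
\end{equation}
The image of the first is the set where the edges $(\sigma_j,z_j)$ with $\sigma_j\neq z_j$ have positive length.
The image of the second is the set where $s>0$ at the gap between $\tau_1$ and $\tau_2$.
Cutting gives continuous inverses, so both maps are open embeddings.
They are associative and commute with each other.

\step{Step 3: The spectral category.}
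Write $\bR^\tau\coloneqq G_\tau\oplus\bR$, with one coordinate after each letter, and put
\[
\cN(\tau)\coloneqq\bD\bigl(Z(\tau)\times A_\tau;\bR^\tau\bigr).
\]
A chart $e\in\cE(\tau,\tau')$ and \eqref{eq:actions} give an open embedding
\[
Z(\tau')\times A_{\tau'}\times G_{\tau/\tau'}\to Z(\tau')\times Y(\tau,\tau')\times A_\tau\to Z(\tau)\times A_\tau .
\]
Since $\bR^\tau=\bR^{\tau'}\oplus G_{\tau/\tau'}$, suspension followed by this embedding is a map $\cN(\tau')\to\cN(\tau)$.
Thus $\cN$ is a continuous contravariant functor on $\cE_{LL'}$.
For $L>L'$ define
\begin{equation}\label{eq:hom}
\sC_\bS(L,L')\coloneqq\hocolim_{\tau\in\cE_{LL'}^{\mathrm{op}}}\cN(\tau).
\end{equation}
Here we use the bar construction, after replacing each $\cE(\tau,\tau')$ by the realization of its singular complex.
The second map in \eqref{eq:actions} gives natural and associative maps $\cN(\tau_1)\wedge\cN(\tau_2)\to\cN(\tau_1\tau_2)$.
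The bar construction commutes with external smash products.
So these maps define a strictly associative composition on $\sC_\bS$.

\step{Step 4: Cells.}
Give the stratum $(\tau',I)$ the degree
\[
\deg(\tau',I)\coloneqq m-\#I-\textstyle\sum_j|z_j| .
\]
Setting some $s_j$ to $0$ raises the degree by $1$.
Discarding an operation $c$ raises it by $d(c)\ge1$.
So the union $Z_{\le q}(\tau)$ of the strata of degree at most $q$ is open, and $Z_{\le q}\setminus Z_{\le q-1}$ is the topological disjoint union of its strata.
Grafting preserves $(\tau',I)$, and juxtaposition adds degrees.
Replacing $Z$ by $Z_{\le q}$ in \eqref{eq:hom} therefore defines a finite multiplicative filtration of $\sC_\bS$.

By \eqref{eq:fiber}, the $q$-th quotient of $\cN(\tau)$ is the sum of the spectra $\bD(Z(\tau;\tau',I)\times A_\tau;\bR^\tau)$ over all $(\tau',I)$ of degree $q$.
Put
\[
P(\tau',I)\coloneqq\bD\bigl((0,\infty)^I\times A_{\tau'};\bR^{\tau'}\bigr)\simeq S^{q}.
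\]
By Proposition~\ref{prop:atiyah}, the action map
\[
\cE(\tau,\tau')_+\wedge P(\tau',I)\to\bD\bigl(Z(\tau;\tau',I)\times A_\tau;\bR^\tau\bigr)
\]
is an equivalence, natural in $\tau$.
The homotopy colimit of the free functor on the left is $P(\tau',I)$.
Hence the $q$-th quotient of $\sC_\bS(L,L')$ is a wedge of $q$-spheres, one for each $(\tau',I)$ of degree $q$.

\step{Step 5: Proof of (i).}
Cut $\tau'$ after the positions in $I$.
This writes each cell as a string of bar words $[z_1|\cdots|z_i]\,[z_{i+1}|\cdots]\cdots$.
By \eqref{eq:actions}, the product of cells is concatenation.

The boundary of the cell $(\tau',I)$ can be computed at the object $\tau=\tau'$.
There it is the coboundary, in compactly supported cohomology, from the stratum $(0,\infty)^I\subset Z(\tau')$ to the adjacent strata of degree one less.
These are of two kinds.
\begin{itemize}
\item
One more $s_j$ is positive.
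This splits a bar word in two, with coefficient $\pm1$.

\item
A subword $\sigma$ of one bar word is replaced by $z$, where $d(\sigma;z)=1$.
The stratum is $\cX(\sigma;z)\times(0,\infty)\times(0,\infty)^I$, and each point of $\cX(\sigma;z)$ contributes the sign of its framing.
\end{itemize}
Orienting a cell by the virtual vector space $\bR^{\tau'}-(A_{\tau'}\oplus\bR^I)$, the remaining signs are those of the Koszul rule.
So the cellular chains form the cobar construction on the bar construction of $\sC_\lin$.
The standard $A_\infty$-functor $(x_1,\ldots,x_k)\mapsto[x_1|\cdots|x_k]$ from $\sC_\lin$ to this dg category is a quasi-isomorphism.
Now Proposition~\ref{prop:cellular} gives (i).

\step{Step 6: Proof of (ii)--(iv).}
The forests with at most $m$ trees form an open subset of $Z(\tau)$, preserved by grafting.
For $m\ge2$, the space of forests with exactly $m$ trees has a factor $[0,\infty)$, so its one-point compactification is contractible.
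By \eqref{eq:fiber}, we may therefore use only the forests with $m=1$ in \eqref{eq:hom}.
Step 4, applied to these, gives (ii).

For (iii), compute the attaching map at the object $\tau=x$.
Apart from the factor $(0,\infty)$ of $s_1$, the relevant part of $Z(x)$ is the open cone on $M\coloneqq\cX(x;y)$.
The connecting map is dual to $\Sigma M_+\to\Sigma S^0$.
Proposition~\ref{prop:atiyah} identifies it with the Pontryagin--Thom map $S^{\dim M}\to\Sigma^\infty M_+$, and passing to the homotopy colimit composes this with $M_+\to S^0$.
The composite is the framed bordism class of $M$.

For (iv), note that $Z(\tau)$ and $\cE(\tau,\tau')$ involve only objects that occur in $\tau$.
So the inclusion of the words of $\sC'$ induces a filtered functor $\sC'_\bS\to\sC_\bS$.
It is a bijection on the cells in (ii).
\end{proof}

\subsection{The Fukaya category over the sphere spectrum}\label{ssec:fuk}

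We can now prove the main result.
Functors and equivalences of spectral categories are understood in the $\infty$-categorical sense.

\begin{theorem}\label{thm:main}
Let $X$ be a stably polarized Liouville domain.
Then there is a spectral category $\Fuk(X;\bS)$, whose objects are the branes in $X$ and whose morphism spectra are finite, such that:
\begin{enumerate}
\item[\bf(i)]
$\bZ\wedge\Fuk(X;\bS)$ is equivalent to $\Fuk(X;\bZ)$.

\item[\bf(ii)]
Isotopic branes are isomorphic.
Different choices in the construction give equivalent categories, by an equivalence that preserves the isomorphism class of each brane.

\item[\bf(iii)]
Let $\sC$ be the flow category of polygons of a finite sequence of branes as in Theorem~\ref{thm:polygons}.
Then there is a functor $\sC_\bS\to\Fuk(X;\bS)$ which is an equivalence on morphisms from $L$ to $L'$ whenever $L>L'$.
\end{enumerate}
\end{theorem}

\begin{proof}
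Each brane has a real phase function $\vartheta_L$, normalized so that the degree of $z\in\Mor(L,L')$ differs from $\vartheta_{L'}(z)-\vartheta_L(z)$ by at most a constant depending on the dimensions.
Call an infinite sequence of branes \emph{exhaustive} if
\begin{itemize}
\item it satisfies the hypotheses of Theorem~\ref{thm:polygons},
\item $\max\vartheta_{L_j}\to-\infty$, and
\item every brane is isotopic to a shift of $L_j$ for infinitely many $j$.
\end{itemize}
There are only countably many isotopy classes of branes.
So, by perturbing and shifting representatives, we can extend any finite sequence as in (iii) to an exhaustive one.
Fix an exhaustive sequence, and let $\sC_\bS$ be given by Theorems~\ref{thm:polygons} and~\ref{thm:realize}.

\step{Step 1: Quasi-isomorphisms.}
Call $f\in\pi_*\sC_\bS(L,L')$ a \emph{quasi-isomorphism} if its Hurewicz image is invertible in the cohomology category of $\Fuk(X;\bZ)$.
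Composition with such an $f$, on either side, is a homology isomorphism between morphism spectra, provided that both go from a larger object to a smaller one.
These spectra are finite, so it is then an equivalence.

Suppose that $L>L'$ and that $L$ is isotopic to a shift of $L'$.
Apply Theorem~\ref{thm:realize} to the flow category of Lemma~\ref{lem:isotopy}.
Its morphism spectra from $L$ to $\bullet$ and from $\bullet$ to $L'$ are $S^0$ and $S^{-m}$.
By Theorem~\ref{thm:realize}(iv), its morphism spectrum from $L$ to $L'$ is equivalent to $\sC_\bS(L,L')$.
Composition therefore gives an element of $\pi_{-m}\sC_\bS(L,L')$.
Its Hurewicz image is the continuation class up to sign, so it is a quasi-isomorphism.

\step{Step 2: Localization.}
Consider the stable $\infty$-category of covariant $\sC_\bS$-modules, and put $h_L\coloneqq\sC_\bS(L,-)$.
Call a module \emph{local} if every quasi-isomorphism acts on it by an equivalence.
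Let $\widehat L$ be the localization of $h_L$, and define
\[
\Fuk(X;\bS)(L,K)\coloneqq\operatorname{Hom}(\widehat K,\widehat L)\simeq\widehat L(K).
\]
Every other brane is isotopic to a shift of a term $L$ of the sequence, and we represent it by the corresponding suspension of $\widehat L$.

To compute $\widehat L$, choose terms $L=L^{(0)}<L^{(1)}<\cdots$ isotopic to shifts of $L$.
By Step 1 there are quasi-isomorphisms from $L^{(i+1)}$ to $L^{(i)}$.
Let $M$ be the homotopy colimit of the suitably suspended modules $h_{L^{(i)}}$.
By the Yoneda lemma, $h_L\to M$ induces an equivalence on maps into any local module.
By Step 1, the system defining $M(K)$ consists of equivalences as soon as $L^{(i)}>K$, and $M$ is local.
Hence $\widehat L\simeq M$.
It follows that the morphism spectra are finite, and that the canonical functor $\sC_\bS\to\Fuk(X;\bS)$ satisfies
\begin{equation}\label{eq:ordered}
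\sC_\bS(L,K)\xrightarrow{\ \simeq\ }\Fuk(X;\bS)(L,K)\qquad\text{for }L>K .
\end{equation}
Quasi-isomorphisms become invertible, so isotopic branes are isomorphic.
In particular, each object is isomorphic to suspensions of arbitrarily late terms.
So a functor out of $\Fuk(X;\bS)$, or out of its base change, is fully faithful as soon as it is so on the pairs $L>K$.

\step{Step 3: Proof of (i).}
By Theorems~\ref{thm:polygons} and~\ref{thm:realize}(i), there is a functor $\bZ\wedge\sC_\bS\simeq\sC_\lin\to\Fuk(X;\bZ)$.
Extension of scalars sends $h_L$ to the module represented by $L$ and inverts the quasi-isomorphisms.
So it factors through the localization, and induces a functor $\bZ\wedge\Fuk(X;\bS)\to\Fuk(X;\bZ)$.
This functor is essentially surjective.
It is fully faithful on the pairs $L>K$ by \eqref{eq:ordered}, and hence is an equivalence.

\step{Step 4: Proof of (ii) and (iii).}
First pass to an exhaustive subsequence, keeping all choices.
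The functor of Theorem~\ref{thm:realize}(iv) preserves quasi-isomorphisms, so it induces a functor between the localizations.
That functor is fully faithful by \eqref{eq:ordered}, and essentially surjective by Step 1.

Now take two exhaustive sequences, each with its own choices.
Suppose first that their union is pairwise transverse and has no triple intersections.
Since the phases tend to $-\infty$, we can interleave exhaustive subsequences of the two into a single exhaustive sequence.
By Theorem~\ref{thm:polygons} and Remark~\ref{rmk:induction}, the choices on the two subsequences extend to it.
The previous paragraph then gives a chain of equivalences between the two categories, each preserving the isomorphism classes of branes.
In general, compare both sequences with a third one that is in general position with each.
It exists because this imposes countably many open and dense conditions on each term.
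This proves (ii).

For (iii), extend the given finite sequence and its choices to an exhaustive sequence, and apply \eqref{eq:ordered} and (ii).
\end{proof}

\begin{remark}
Exactness and the polarization are used only to obtain Theorem~\ref{thm:polygons} and the continuation elements.
Theorem~\ref{thm:realize} applies to any moduli problem that supplies the data of Definition~\ref{def:flow}.
\tri
\end{remark}

\end{document}
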